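\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,fullpage,hyperref}

\newcommand{\E}{{\mathbf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\top}{\mathsf{T}}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\MAD}{MAD}
\DeclareMathOperator{\IQM}{IQM}
\DeclareMathOperator{\Safe}{Safe}
\DeclareMathOperator{\Refl}{Refl}
\DeclareMathOperator{\clip}{clip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Tuning-Free Robust Gaussian Mean and Covariance Estimation\\ in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
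\maketitle

\begin{abstract}
Suppose that an adversary inspects $N$ independent Gaussian vectors with mean $\mu$ and covariance $\Sigma$ and overwrites $\eps N$ of them. For an arbitrary norm, we construct an estimator $\widehat\mu$ that is given none of $\Sigma,\eps,\delta$ and satisfies, for all $N$, all $\eps<1/2$ and all $\delta$, with probability at least $1-\delta$,
\[
\|\widehat\mu-\mu\|\le C\left(\frac{\E\|G\|+\sigma\sqrt{\log(e/\delta)}}{\sqrt{(1-2\eps)N}}+\sigma\eps\sqrt{\log\frac{e}{1-2\eps}}\right).
\]
Here $G\sim\mathcal N(0,\Sigma)$ and $\sigma^2$ is its weak variance. The bound is optimal for every norm and every $\Sigma$, even among estimators that know $\Sigma,\eps,\delta$. For centered data and an arbitrary norm on symmetric matrices, we construct a tuning-free estimator $\widehat\Sigma$ such that, for $\eps\le0.49$ and $\log(e/\delta)\le N$, with probability at least $1-\delta$,
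\[
\|\widehat\Sigma-\Sigma\|\le C\left(\E\|S_N-\Sigma\|+\sigma_*\sqrt{\frac{\log(e/\delta)}{N}}+\sigma_*\eps\right).
\]
Here $S_N$ is the sample covariance of the clean data and $\sigma_*^2$ is the corresponding weak variance. This bound is locally minimax in every norm once $N\ge C\operatorname{rank}(\Sigma)$. In particular, we obtain dimension-free bounds, linear in $\eps$, for the Frobenius norm and for the trace.

The main new tool is an exactly unbiased estimating equation of bounded influence for the mean of a Gaussian quadratic form whose spectrum is unknown.
\end{abstract}

\section{Robust mean estimation in an arbitrary norm}

How much accuracy is lost when a Gaussian sample contains outliers? The question goes back to Huber \cite{Hub64}, and in high dimension its benchmark is Gaussian concentration \cite{Bor75,TIS76}. Fix a norm, or just a seminorm, $\|\cdot\|$ on $\R^d$. For $G\sim\mathcal N(0,\Sigma)$ put
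\[
w=\E\|G\|,\qquad \sigma=\max_{\|x\|_2\le1}\|\Sigma^{1/2}x\|.
\]
If $Y_1,\dots,Y_N$ are independent with law $\mathcal N(\mu,\Sigma)$, then, with probability at least $1-\delta$,
\begin{equation}\label{eq:btis}
\Big\|\frac1N\sum_{i=1}^NY_i-\mu\Big\|\le\frac{w+\sigma\sqrt{2\log(1/\delta)}}{\sqrt N}.
\end{equation}
In the strong contamination model we observe instead vectors $X_1,\dots,X_N$ with $X_i\ne Y_i$ for at most $k$ indices. The indices and the new values may depend on the whole clean sample. Throughout the paper,
\[
0\le k<N/2,\qquad \eps=k/N,\qquad m=N-2k,\qquad \delta\in(0,1),\qquad u=\log(e/\delta).
\]

Minasyan and Zhivotovskiy \cite[Theorem 1]{MZ23} proved that, for a suitable estimator, \eqref{eq:btis} survives contamination up to a constant factor and an additive term $\sigma\eps$. Their theorem has three restrictions. The norm is Euclidean, so that $w^2\le\tr(\Sigma)$ and $\sigma^2=\|\Sigma\|_\op$. The level $\eps$ is below a small constant. The estimator must be told the effective rank $\mathbf r(\Sigma)=\tr(\Sigma)/\|\Sigma\|_\op$ up to a constant factor, which they learn from the data when $N\ge C(\mathbf r(\Sigma)+u)$. Our first result removes all three.

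\begin{theorem}[Gaussian mean]\label{thm:mean}
There is an absolute constant $C$ with the following property. The estimator $\widehat\mu$ in \eqref{eq:muhat}, which uses only the sample and the seminorm, satisfies for all $\mu$, $\Sigma$, $N$, $k<N/2$ and $\delta$, with probability at least $1-\delta$,
\begin{equation}\label{eq:meanrate}
\|\widehat\mu-\mu\|\le C\left(\frac{w+\sigma\sqrt u}{\sqrt{N-2k}}+\sigma\eps\sqrt{\log\frac e{1-2\eps}}\right).
\end{equation}
For every seminorm, every $\Sigma$, $N$, $k$ and every $\delta\le1/50$, this is optimal up to the value of $C$ (Proposition \ref{prop:lowmean}).
\end{theorem}

The range $\eps\uparrow1/2$ was studied very recently for the squared Euclidean risk. Peng and Neykov \cite{PN26} found the minimax rate for a known isotropic covariance, and listed the case of unknown variance as open. Hammami \cite{Ham26} obtained the rate
\[
\frac{\tr(\Sigma)}{N-2k}+\|\Sigma\|_\op\,\eps^2\log\frac e{1-2\eps}
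\]
for a general \emph{known} $\Sigma$, by estimating separately on its spectral blocks. Both papers also allow constraints on $\mu$, which we do not consider. Since $\widehat\mu$ does not depend on $\delta$, we can integrate \eqref{eq:meanrate} and recover this rate with $\Sigma$ entirely unknown.

For general norms, the estimators of \cite{LM19,DL21,ORe23} are designed for heavy tails and are tuned to the confidence or contamination level. On Gaussian data the contamination term is $\sigma\sqrt\eps$ in \cite{DL21}, and the trimmed means of \cite{LM21,ORe23} give $\sigma\eps\sqrt{\log(1/\eps)}$. Our estimator trims a \emph{fixed} proportion of the data and uses the median only as a safeguard.

\begin{framed}
Write $\clip(x;a,b)=\min\{\max\{x,a\},b\}$ for $a\le b$. For $x\in\R^N$ with order statistics $x_{(1)}\le\dots\le x_{(N)}$, and $j=\lfloor N/4\rfloor$, let
\[
\Med(x)=x_{(\lceil N/2\rceil)},\quad \MAD(x)=\Med\big((|x_i-\Med(x)|)_{i\le N}\big),\quad \IQM(x)=\frac{1}{N-2j}\sum_{i=j+1}^{N-j}x_{(i)}.
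\]
For a real number $T$, its \emph{safeguarded} value is
\[
\Safe_K(T;x)=\clip\big(T;\ \Med(x)-K\MAD(x),\ \Med(x)+K\MAD(x)\big).
\]
Fix a bounded countable set $V$ with $\|y\|=\sup_{v\in V}|\langle y,v\rangle|$, and let $x_v=(\langle X_i,v\rangle)_{i\le N}$. Set
\begin{equation}\label{eq:muhat}
T_v=\Safe_6(\IQM(x_v);x_v),\qquad \widehat\mu=\argmin_{y\in\R^d}\ \sup_{v\in V}|T_v-\langle y,v\rangle|.
\end{equation}
\end{framed}

The analysis in \cite{MZ23} extends to distributions with five properties: central symmetry, a common law for all standardized marginals, two regularity conditions at the median, and sub-Gaussian tails. Its authors ask whether the last can be avoided. It can, and central symmetry alone suffices.

\begin{theorem}[Symmetric distributions]\label{thm:sym}
There are absolute constants $c,C>0$ with the following property. Let $Y_1,\dots,Y_N$ be i.i.d.\ and integrable, with $Y_1-\mu$ distributed as $\mu-Y_1$, and let $\sigma_1=\sup_{v\in V}\E|\langle Y_1-\mu,v\rangle|$. Define $\widetilde\mu$ by \eqref{eq:muhat} with $T_v=\IQM(x_v)$. If $\sqrt{u/N}+\eps\le c$, then, with probability at least $1-\delta$,
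\[
\|\widetilde\mu-\mu\|\le C\left(\E\Big\|\frac1N\sum_{i=1}^NY_i-\mu\Big\|+\sigma_1\Big(\sqrt{\frac uN}+\eps\Big)\right).
\]
\end{theorem}

For the Euclidean norm and a finite covariance $\Sigma$, the right-hand side is at most $C\|\Sigma\|_\op^{1/2}(\sqrt{\mathbf r(\Sigma)/N}+\sqrt{u/N}+\eps)$, which is the Gaussian rate.

\paragraph{Notation.} The letters $c,C$ stand for positive absolute constants whose values vary between occurrences. We write $\|\cdot\|_2$, $\|\cdot\|_\op$, $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, $\preceq$ for the positive semi-definite order, and $\Phi$ for the standard normal distribution function. Each $\argmin$ is over a convex function that is coercive modulo its directions of constancy, and we take the minimizer of least Euclidean norm. In all upper bounds the good event depends only on the clean sample, so the bound holds for all contaminations at once.

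\paragraph{Related literature.} Fitting a vector to robust estimates of its projections is a standard device \cite{LM19,LM21,PBR20,MZ23}. Controlling a bounded Lipschitz score by contraction, as in Lemma \ref{lem:uniform}, follows \cite{Min18,LM21,ORe23}. That symmetry removes the bias of such scores is classical, and it is used in high dimension, with dimension-dependent bounds, in \cite{PBR20,NST23}. Our union bound over subsamples is the resilience argument of \cite{SCV18}. The sources of the lower bound techniques are given in Section \ref{sec:lower}.

\section{Covariance estimation}

As in \cite{MZ23}, we now take $\mu=0$. Let $\|\cdot\|$ be any seminorm on symmetric $d\times d$ matrices. Write it as $\|\Gamma\|=\sup_{A\in\mathcal A}|\tr(A\Gamma)|$ for a bounded countable set $\mathcal A$ of symmetric matrices. The analogs of $w/\sqrt n$ and $\sigma$ are
\[
R_n=\E\Big\|\frac1n\sum_{i=1}^nY_iY_i^\top-\Sigma\Big\|,\qquad
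\sigma_*=\max_{\|\Delta\|_F\le1}\|\Sigma^{1/2}\Delta\Sigma^{1/2}\|=\sup_{A\in\mathcal A}\|\Sigma^{1/2}A\Sigma^{1/2}\|_F .
\]
By Jensen's inequality, $R_n$ is non-increasing and $nR_n$ is non-decreasing in $n$.

For the operator norm and small $\eps$, \cite[Theorem 2]{MZ23} gives the error $C\|\Sigma\|_\op(\sqrt{\mathbf r(\Sigma)/N}+\sqrt{u/N}+\eps)$. This removes a factor $\log(1/\eps)$ from the bound of \cite{AZ22}. That estimator needs approximations of $\mathbf r(\Sigma)$ and $\|\Sigma\|_\op$, an accurate value of a functional $\tr(H\Sigma)$, and a matrix that dominates $\Sigma$ and has comparable trace. The matrix is constructed there only for $N\ge Cd$, and the tuning assumes that the adversary keeps blocks of the sample independent.

For other norms, trimming \cite{ORe23} costs $\sigma_*\eps\log(1/\eps)$. The same logarithm separates the upper and lower Frobenius bounds of the recent work \cite{OJN26} on constrained covariances. A Frobenius error linear in $\eps$ is known when $N$ grows polynomially with $d$; see, for example, \cite{DKK18}. We obtain linear dependence in every norm, with no side information and no condition on the dimension.

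\begin{theorem}[Gaussian covariance]\label{thm:cov}
There is an absolute constant $C$ with the following property. The estimator $\widehat\Sigma$ in \eqref{eq:sigmahat} uses only the sample and the seminorm. If $\eps\le0.49$ and $u\le N$, then, with probability at least $1-\delta$,
\begin{equation}\label{eq:covrate}
\|\widehat\Sigma-\Sigma\|\le C\left(R_N+\sigma_*\Big(\sqrt{\frac uN}+\eps\Big)\right).
\end{equation}
More generally, for all $N$, $k<N/2$ and $\delta$, with $\Lambda=\log(N/m)+u/m$ and probability at least $1-\delta$,
\begin{equation}\label{eq:covfull}
\|\widehat\Sigma-\Sigma\|\le C\left(\sqrt{1+\Lambda}\,R_m+\sigma_*\Big(\sqrt{\frac um}+\Lambda\Big)\right).
\end{equation}
For every seminorm, \eqref{eq:covrate} is locally minimax when $\delta\le1/50$ and $N\ge C\operatorname{rank}(\Sigma)$ (Proposition \ref{prop:lowcov}).
\end{theorem}

Put $\gamma=\sqrt{u/N}+\eps$. Three choices of the seminorm in \eqref{eq:covrate} give
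\begin{align*}
\|\widehat\Sigma-\Sigma\|_\op&\le C\|\Sigma\|_\op\big(\sqrt{\mathbf r(\Sigma)/N}+\mathbf r(\Sigma)/N+\gamma\big),\\
\|\widehat\Sigma-\Sigma\|_F&\le C\big(\tr(\Sigma)/\sqrt N+\|\Sigma\|_\op\,\gamma\big),\\
|\tr(H\widehat\Sigma)-\tr(H\Sigma)|&\le C\|\Sigma^{1/2}H\Sigma^{1/2}\|_F\,\gamma\qquad\text{for a given symmetric }H.
\end{align*}
The first line uses the bound $R_N\le C\|\Sigma\|_\op(\sqrt{\mathbf r(\Sigma)/N}+\mathbf r(\Sigma)/N)$ of \cite{KL17}. The other two follow by computing second moments. For $N\ge\mathbf r(\Sigma)+u$ the first line is the rate of \cite{MZ23}; for smaller $N$ that rate is attained by the zero matrix. The third line improves \cite[Proposition 2]{MZ23}, where $H\succeq0$ and the error is proportional to $\tr(H\Sigma)$, which can be $\sqrt d$ times larger.

The difficulty is that $Y^\top AY$ is skewed. If $A$ has rank one, its law is known up to scale, so a quantile can be converted into the mean by a universal constant. This is what happens in \cite{MZ23}. For general $A$ the bias of a quantile depends on the unknown spectrum of $\Sigma^{1/2}A\Sigma^{1/2}$. The following statistic avoids estimating that spectrum.

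\begin{framed}
Split the first $4n$ observations into $n=\lfloor N/4\rfloor$ blocks of four. Turn a block $(X_1,X_2,X_3,X_4)$ into the complex $d\times2$ matrix $Z=2^{-1/2}(X_1+\mathrm iX_2,\ X_3+\mathrm iX_4)$. For $A\in\mathcal A$, form the Hermitian $2\times2$ matrix $M=Z^*AZ$, and call these matrices $M_1,\dots,M_n$. If $M$ has eigenvalues $\lambda_1\le\lambda_2$, put
\[
q_p(M)=(1-p)\lambda_1+p\lambda_2,\qquad p\in[0,1].
\]
Let $\nu_A$ be the law of $q_p(M_j)$ when $j$ and $p$ are independent and uniform on $\{1,\dots,n\}$ and $[0,1]$. Let $a\le b$ be its lower and upper quartiles, $t=(a+b)/2$ and $s=(b-a)/2$. With the biweight $F(y)=(1-y^2/4)_+^2$, the \emph{reflected mean} is
\[
\Refl_A=\clip\left(\frac{\sum_j\int_0^1q_{1-p}(M_j)\,F\big((q_p(M_j)-t)/s\big)\,dp}{\sum_j\int_0^1F\big((q_p(M_j)-t)/s\big)\,dp};\ a,\ b\right).
\]
We set $\Refl_A=a$ if $s=0$, and $\Refl_A=0$ if $N<4$. With $x_A=(X_i^\top AX_i)_{i\le N}$, let
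\begin{equation}\label{eq:sigmahat}
T_A=\Safe_{1000}(\Refl_A;x_A),\qquad\widehat\Sigma=\argmin_{\Gamma=\Gamma^\top}\ \sup_{A\in\mathcal A}|T_A-\tr(A\Gamma)|.
\end{equation}
\end{framed}

The weight is computed at the point $q_p$, but the value being averaged is its mirror image $q_{1-p}$. On clean data the two are independent, so weighting creates no bias. On arbitrary data, a block whose eigenvalues are far apart receives weight only for a short range of $p$, so its influence is bounded.

\begin{remark}
If $\|\cdot\|$ is a norm, the minimum in \eqref{eq:sigmahat} may be restricted to $\Gamma\succeq0$ with no change in the proof. If the mean is unknown, apply the theorem to the $\lfloor N/2\rfloor$ vectors $(X_{2i-1}-X_{2i})/\sqrt2$, of which at most $k$ are corrupted.
\end{remark}

\section{Identities and inequalities for Gaussian quadratic forms}

In this section $Y_i=\Sigma^{1/2}g_i$ with $g_i$ independent standard Gaussian vectors. For a symmetric $A$ we put $B=\Sigma^{1/2}A\Sigma^{1/2}$ and $f_A(y)=y^\top Ay-\tr(A\Sigma)$. If $Y,Y'$ are independent copies of $Y_1$, then so are $Y_\pm=(Y\pm Y')/\sqrt2$, and
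\begin{equation}\label{eq:polar}
Y^\top AY'=\tfrac12\big(f_A(Y_+)-f_A(Y_-)\big).
\end{equation}

The first lemma is the $2\times2$ case of the classical link between the eigenvalues and the diagonal of a unitarily invariant matrix (see \cite{CDKW14}). We are not aware of an earlier use of it in robust estimation.

\begin{lemma}[Reflection identity]\label{lem:reflect}
Let $M=Z^*AZ$ be built from $Y_1,\dots,Y_4$, and let $p$ be uniform on $[0,1]$ and independent of $M$. Then $q_p(M)$ and $q_{1-p}(M)$ are independent and identically distributed. Their common law is log-concave (possibly a point mass), with mean $\tr(A\Sigma)$ and variance $\|B\|_F^2$.
\end{lemma}

\begin{proof}
The matrix $Z$ is $\Sigma^{1/2}$ times a matrix of independent standard complex Gaussians. Hence $M$ has the same law as $U^*MU$, where $U$ is an independent Haar unitary $2\times2$ matrix. Condition on $M$. In an eigenbasis of $M$, the first column of $U$ is uniform on the unit sphere of $\mathbb C^2$, so the squared modulus $p$ of its second coordinate is uniform on $[0,1]$. The diagonal of $U^*MU$ is therefore $(q_p(M),\tr M-q_p(M))=(q_p(M),q_{1-p}(M))$.

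So this pair is distributed as $(M_{11},M_{22})$. Now $M_{11}=\frac12(Y_1^\top AY_1+Y_2^\top AY_2)$, and $M_{22}$ is the same function of $Y_3,Y_4$. Diagonalizing $B$ writes $M_{11}$ as a linear combination of independent standard exponential variables, whose coefficients are the eigenvalues of $B$. This gives the mean and the variance. Log-concavity is preserved by convolution.
\end{proof}

We identify a Hermitian $2\times2$ matrix with the vector $(M_{11},M_{22},\operatorname{Re}M_{12},\operatorname{Im}M_{12})\in\R^4$. By Weyl's inequality, each eigenvalue is a $\sqrt2$-Lipschitz function of this vector.

\begin{lemma}[Bounded influence]\label{lem:influence}
For a Hermitian $2\times2$ matrix $M$, $t\in\R$ and $s>0$, let
\[
h(M,t,s)=\int_0^1q_{1-p}(M)\,F\big((q_p(M)-t)/s\big)\,dp .
\]
Then $|h(M,t,s)|\le|t|+6s$, and $h$ is $50$-Lipschitz on the set $\{(M,t,s):s>0,\ |t|\le2s\}$.
\end{lemma}

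\begin{proof}
The function $F$ is $C^1$, vanishes outside $[-2,2]$, and satisfies $0\le F\le1$ and $|F'|\le1$. Let $J=\{p\in[0,1]:|q_p-t|\le2s\}$. Its length satisfies $|J|\le1$ and $|J|(\lambda_2-\lambda_1)\le4s$. For $p\in J$,
\[
|q_{1-p}|\le|q_p|+\lambda_2-\lambda_1\le|t|+2s+\lambda_2-\lambda_1 .
\]
Hence $\int_J|q_{1-p}|\,dp\le|t|+6s$, which proves the first claim.

Next view $h$ as a function of $(\lambda_1,\lambda_2,t,s)$ on the convex set where $\lambda_1\le\lambda_2$, $s>0$ and $|t|\le2s$. Move along a segment with all four velocities at most $1$ in absolute value. For $p\in J$, the derivative of $y_p=(q_p-t)/s$ is at most $(2+|y_p|)/s\le4/s$ in absolute value. So the derivative of $h$ is at most
\[
1+\frac4s\int_J|q_{1-p}|\,dp\le33
\]
in absolute value. Finally, $33\sqrt2<50$.
\end{proof}

The next two lemmas serve the safeguard.

\begin{lemma}[Small balls]\label{lem:smallball}
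The inequality
\begin{equation}\label{eq:smallball}
\Pr\big(|\zeta-y|\le2|y|/K\big)\le1/4\qquad\text{for all }y\ne0
\end{equation}
holds with $K=6$ if $\zeta$ is a centered Gaussian variable, and with $K=1000$ if $\zeta=f_A(Y_1)$.
\end{lemma}

\begin{proof}
The case $\zeta=0$ is trivial. For a Gaussian variable and $y>0$, the density decreases on $[0,\infty)$. So $[2y/3,4y/3]$ carries at most half of the mass of $[0,4y/3]$, and that mass is at most $1/2$. The case $y<0$ is symmetric.

For the quadratic form, scale so that $\zeta=\sum_i\beta_i(\eta_i^2-1)$ with independent standard normal $\eta_i$ and $\sum_i\beta_i^2=1$. If $|y|\ge4$, Chebyshev's inequality bounds the probability by $2/(3.99)^2<1/4$. If $|y|<4$, then $2|y|/K\le r:=0.008$. The characteristic function $\varphi$ of $\zeta$ satisfies
\[
|\varphi(x)|=\prod_i(1+4x^2\beta_i^2)^{-1/4}\le(2|x|)^{-1/2}.
\]
Let $\eta$ be standard normal. Since $\E|\eta|^{-1/2}<2$,
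\[
\Pr(|\zeta-y|\le r)\le\sqrt e\,\E e^{-(\zeta-y)^2/(2r^2)}\le\sqrt e\,\E|\varphi(\eta/r)|\le2\sqrt{er/2}<1/4.\qedhere
\]
\end{proof}

\begin{lemma}[Few large values]\label{lem:few}
Let $1\le j\le N$ and $\ell=\log(eN/j)+u/j$. With probability at least $1-\delta$, for every $A\in\mathcal A$, fewer than $j$ indices $i\le N$ satisfy $|f_A(Y_i)|>C(\sqrt\ell\,R_j+\ell\sigma_*)$.
\end{lemma}

\begin{proof}
Consider first $g=(g_1,\dots,g_j)$, and let
\[
\Xi(g)=\sup_{A\in\mathcal A}\frac1j\sum_{i=1}^j\big(|g_i^\top Bg_i-\tr B|+\|Bg_i\|_2\big).
\]
We have $\E|f_A(Y_1)|\le\sqrt2\sigma_*$. Symmetrization, contraction and desymmetrization \cite[Chapter 11]{BLM13} then give
\[
\E\sup_{A\in\mathcal A}\frac1j\sum_{i=1}^j|f_A(Y_i)|\le\sqrt2\sigma_*+CR_j .
\]
Also $\|Bg_i\|_2=\sqrt{\pi/2}\,\E\big[|Y_i^\top AY_i'|\,\big|\,g_i\big]$ for an independent copy $Y_i'$. By Jensen's inequality and \eqref{eq:polar}, the second part of $\Xi$ obeys the same bound up to the factor $\sqrt{\pi/2}$. Thus $\E\Xi\le\kappa:=C(\sigma_*+R_j)$, and the closed set $\{\Xi\le2\kappa\}$ has Gaussian measure at least $1/2$.

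By Gaussian isoperimetry \cite{Bor75}, $g$ lies within Euclidean distance $\sqrt{2x}$ of such a set with probability at least $1-e^{-x}$. Taking $x=j\ell$, we can write $g=g^0+z$ with $\Xi(g^0)\le2\kappa$ and $\sum_i\|z_i\|_2^2\le2j\ell$.

Fix $A$. Fewer than $j/2$ indices have a summand larger than $4\kappa$ in $\Xi(g^0)$, and fewer than $j/2$ have $\|z_i\|_2^2>4\ell$. For an index in neither group,
\[
|f_A(Y_i)|\le|(g_i^0)^\top Bg_i^0-\tr B|+2\|Bg_i^0\|_2\|z_i\|_2+\|B\|_\op\|z_i\|_2^2\le4\kappa+16\kappa\sqrt\ell+4\ell\sigma_* .
\]
As $\ell\ge1$, this is at most $C(\sqrt\ell R_j+\ell\sigma_*)$. Apply the argument to each of the at most $(eN/j)^j$ sets of $j$ indices. The total failure probability is at most $(eN/j)^je^{-j\ell}=e^{-u}\le\delta$.
\end{proof}

\section{Auxiliary results}

We use Maurer's vector contraction inequality \cite{Mau16}. Let $\mathcal S$ be countable, and let $\psi_i:\mathcal S\to\R$ and $\chi_i:\mathcal S\to\ell_2$ satisfy $|\psi_i(x)-\psi_i(x')|\le\|\chi_i(x)-\chi_i(x')\|_2$. Then, for independent random signs,
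\begin{equation}\label{eq:maurer}
\E\sup_{x\in\mathcal S}\sum_i\epsilon_i\psi_i(x)\le\sqrt2\,\E\sup_{x\in\mathcal S}\sum_{i,l}\epsilon_{il}\chi_i(x)_l .
\end{equation}

\begin{lemma}[Uniform deviations]\label{lem:uniform}
Let $W_1,\dots,W_n$ be i.i.d. Let $\mathcal F$ be a countable class of $\R^D$-valued functions, $D\le4$, such that $\E f(W_1)=0$ and $\E\sup_{f\in\mathcal F}|\frac1n\sum_if(W_i)_l|\le R$ for each coordinate $l$. Let $\mathcal P\subseteq[-L,L]^2$, and let $\phi:\R^D\times\mathcal P\to[-7L,7L]$ be $50$-Lipschitz. With probability at least $1-\delta/3$, every sequence $(W_i')$ that differs from $(W_i)$ in at most $k$ places satisfies
\[
\sup_{f\in\mathcal F,\ \theta\in\mathcal P}\Big|\frac1n\sum_{i=1}^n\phi(f(W_i'),\theta)-\E\phi(f(W_1),\theta)\Big|\le C\Big(R+L\Big(\sqrt{\frac un}+\frac kn\Big)\Big).
\]
\end{lemma}

\begin{proof}
By continuity we may take $\mathcal P$ countable. Replacing $W_i'$ by $W_i$ changes each average by at most $14Lk/n$. Consider the supremum for the clean sample, without the absolute value. Symmetrize, and apply \eqref{eq:maurer} conditionally with $\chi_i(f,\theta)=50(f(W_i),\theta)$. The expected supremum is at most
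\[
100\sqrt2\left(\sum_{l=1}^D\E\sup_{f\in\mathcal F}\Big|\frac1n\sum_i\epsilon_if(W_i)_l\Big|+2L\,\E\Big|\frac1n\sum_i\epsilon_i\Big|\right)\le100\sqrt2\Big(8R+\frac{2L}{\sqrt n}\Big).
\]
The last step is desymmetrization. By the bounded differences inequality, the supremum exceeds its expectation by at most $14L\sqrt{\log(6/\delta)/(2n)}$ with probability at least $1-\delta/6$. The same applies to $-\phi$.
\end{proof}

\subsection{Analysis of the one-dimensional statistics}

Call a probability measure $\nu$ on $\R$ \emph{$(L,\xi)$-close} to a centered random variable $\zeta$ if $\max\{\xi,\E|\zeta|\}\le L/100$ and
\[
\Big|\int\clip(x;\alpha,\beta)\,d\nu(x)-\E\clip(\zeta;\alpha,\beta)\Big|\le\xi\qquad\text{whenever }-L\le\alpha\le\beta\le L.
\]
The quartiles $a,b$ of $\nu$ are the smallest points at which its distribution function reaches $1/4$ and $3/4$. Thus $\nu[a,\infty)\ge3/4$, $\nu(-\infty,b]\ge3/4$ and $\nu[a,b]\ge1/2$. We will use the elementary bound
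\begin{equation}\label{eq:clip}
|\clip(T;\alpha,\beta)|\le\max\{|T|,\operatorname{dist}(0,[\alpha,\beta])\}.
\end{equation}

\begin{lemma}\label{lem:onedim}
Let $\nu$ be $(L,\xi)$-close to $\zeta$. In (ii) and (iii), let $\nu$ be the empirical measure of $x\in\R^N$.
\begin{enumerate}
\item[(i)] Each of the half-lines $[L/2,\infty)$ and $(-\infty,-L/2]$ has $\nu$-measure at most $0.08$.
\item[(ii)] If $\zeta$ is symmetric, then $|\IQM(x)|\le2\xi$.
\item[(iii)] If $\zeta$ satisfies \eqref{eq:smallball} with $K\ge2$, then $|\Safe_K(T;x)|\le\max\{|T|,8K\xi\}$ for every $T$.
\item[(iv)] If $\zeta$ is log-concave, the quartiles of $\nu$ satisfy $\operatorname{dist}(0,[a,b])\le9\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\frac4L(\clip(y;L/4,L/2)-L/4)$ lies between the indicator of $[L/2,\infty)$ and $4|y|/L$. Hence $\nu[L/2,\infty)\le4(\E|\zeta|+\xi)/L\le0.08$. The other half-line is treated in the same way.

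(ii) Let $j=\lfloor N/4\rfloor$ and $\beta=\max\{x_{(N-j)},0\}$. By (i), $\beta\le L/2$. The number $\clip(x_{(i)};-\beta,\beta)$ is at least $-\beta$ for $i\le j$, is at least $x_{(i)}$ for $j<i\le N-j$, and equals $\beta$ for $i>N-j$. Since $\E\clip(\zeta;-\beta,\beta)=0$,
\[
(N-2j)\IQM(x)\le\sum_{i=1}^N\clip(x_i;-\beta,\beta)\le N\xi .
\]
So $\IQM(x)\le2\xi$. Apply the same argument to $-x$.

(iii) Let $y=\Med(x)$ and $\theta=|y|/K$. If $\theta\le\MAD(x)$, the clipping interval contains $0$ and \eqref{eq:clip} applies. Otherwise at least half of the $x_i$ lie in $[y-\theta,y+\theta]$. Consider the trapezoid
\[
z\mapsto\clip(z;y-2\theta,y-\theta)-\clip(z;y+\theta,y+2\theta)+3\theta .
\]
It takes values in $[0,\theta]$, equals $\theta$ on $[y-\theta,y+\theta]$, and vanishes outside $[y-2\theta,y+2\theta]$. By (i), $|y|+2\theta\le L$. Closeness and \eqref{eq:smallball} give $\theta/2\le\theta/4+2\xi$, that is, $|y|\le8K\xi$. The clipping interval contains $y$, so \eqref{eq:clip} applies again.

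(iv) Gr\"unbaum's inequality \cite[Lemma 5.4]{LV07} states that a centered log-concave variable satisfies $\Pr(\zeta\ge0)\ge1/e$. Suppose $b<0$; by (i), $b\ge-L$. The function $-\clip(y;b,0)$ takes values in $[0,|b|]$, equals $|b|$ for $y\le b$, and vanishes for $y\ge0$. Hence $\frac34|b|\le(1-1/e)|b|+\xi$, which gives $|b|\le9\xi$. The case $a>0$ is symmetric.
\end{proof}

\begin{lemma}[Majority]\label{lem:majority}
Let $j=\lceil m/4\rceil$. Suppose that at most $2(j-1)$ entries of $y\in\R^N$ lie outside $[-\rho,\rho]$, and that $x$ differs from $y$ in at most $k$ entries. Then $|\Safe_K(T;x)|\le(2K+1)\rho$ for every $T$.
\end{lemma}

\begin{proof}
Since $2(j-1)+k<m/2+k=N/2$, more than half of the $x_i$ lie in $[-\rho,\rho]$. Therefore $|\Med(x)|\le\rho$ and $\MAD(x)\le2\rho$.
\end{proof}

\section{Proofs of main results}

The true parameter is a candidate in \eqref{eq:muhat} and in \eqref{eq:sigmahat}. By the triangle inequality,
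\begin{equation}\label{eq:reduce}
\|\widehat\mu-\mu\|\le2\sup_{v\in V}|T_v-\langle\mu,v\rangle|,\qquad\|\widehat\Sigma-\Sigma\|\le2\sup_{A\in\mathcal A}|T_A-\tr(A\Sigma)|,
\end{equation}
and likewise for $\widetilde\mu$. All our one-dimensional statistics commute with shifts. So we may subtract $\langle\mu,v\rangle$ from the entries of $x_v$, subtract $\tr(A\Sigma)$ from the entries of $x_A$ and $\tr(A\Sigma)I_2$ from each $M_j$, and then bound $|T_v|$ and $|T_A|$. We do this from now on.

Each proof specifies a pair $(\bar R,\bar\sigma)$ and applies Lemma \ref{lem:uniform} at most three times, always with $n\ge N/7$ and $R\le7\bar R$. Recall that $\gamma=\sqrt{u/N}+\eps$. There is thus an absolute constant $C_0\ge1$ such that, with probability at least $1-\delta$, all resulting deviations are at most $\xi=C_0(\bar R+L\gamma)$. We choose
\[
L=200C_0(\bar R+\bar\sigma),\qquad c_0=1/(200C_0).
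\]
If $\gamma\le c_0$, then
\begin{equation}\label{eq:calib}
\max\{\xi,2\bar\sigma\}\le L/100,\qquad\xi\le C(\bar R+\bar\sigma\gamma).
\end{equation}
We may assume $\bar\sigma>0$, since otherwise all centered clean values vanish and the estimators are exact. The numbers $L$ and $\xi$ appear only in the analysis.

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Take $c=c_0$, $\bar R=\E\|\frac1N\sum_iY_i-\mu\|$ and $\bar\sigma=\sigma_1$. Apply Lemma \ref{lem:uniform} to the functions $\langle\cdot-\mu,v\rangle$, $v\in V$, with $\phi(x,\alpha,\beta)=\clip(x;\alpha,\beta)$. By \eqref{eq:calib}, for every $v$ the empirical measure of $x_v$ is $(L,\xi)$-close to $\langle Y_1-\mu,v\rangle$. Lemma \ref{lem:onedim}(ii) gives $|\IQM(x_v)|\le2\xi$ for all $v$. Conclude by \eqref{eq:reduce} and \eqref{eq:calib}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
\emph{Case $\gamma\le c_0$.} Repeat the previous proof with $\bar R=w/\sqrt N$ and $\bar\sigma=\sigma$. On the same event, Lemmas \ref{lem:smallball} and \ref{lem:onedim}(iii) give $|T_v|\le48\xi$ for all $v$. Hence $\|\widehat\mu-\mu\|\le C(w/\sqrt N+\sigma\gamma)$, which implies \eqref{eq:meanrate}.

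\emph{Case $\gamma>c_0$.} Let $j=\lceil m/4\rceil$. By \eqref{eq:btis} and a union bound, with probability at least $1-\delta$, the average of every $j$ clean vectors lies within
\[
\rho=w/\sqrt j+\sigma\sqrt{2\log(eN/j)+2u/j}
\]
of $\mu$. Then, for every $v$, at most $j-1$ of the numbers $\langle Y_i-\mu,v\rangle$ exceed $\rho$, and at most $j-1$ are below $-\rho$. Lemma \ref{lem:majority} and \eqref{eq:reduce} yield
\[
\|\widehat\mu-\mu\|\le26\rho\le C\left(\frac{w+\sigma\sqrt u}{\sqrt m}+\sigma\sqrt{\log\frac e{1-2\eps}}\right).
\]
If $\eps\ge c_0/2$, this is \eqref{eq:meanrate}. Otherwise the logarithm is at most $2$ and $\sqrt{u/m}\ge c_0/2$, so the last term is absorbed by $\sigma\sqrt{u/m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
If $\eps\le0.49$ and $u\le N$, then $m\ge N/50$, $R_m\le50R_N$ and $\Lambda\le C(\eps+u/N)\le C$. So \eqref{eq:covfull} implies \eqref{eq:covrate}, and we prove \eqref{eq:covfull}. Note that $\Lambda\ge2\eps+u/N$.

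\emph{Case $\gamma\le c_0$.} Here $N\ge c_0^{-2}$, so $n=\lfloor N/4\rfloor\ge N/7$. At most $k$ blocks are corrupted. Take $\bar R=R_N$ and $\bar\sigma=\sigma_*$. The centered matrix of a clean block has diagonal entries $\frac12(f_A(Y_1)+f_A(Y_2))$ and $\frac12(f_A(Y_3)+f_A(Y_4))$, and off-diagonal entry
\[
\tfrac12\big(Y_1^\top AY_3+Y_2^\top AY_4\big)+\tfrac{\mathrm i}2\big(Y_1^\top AY_4-Y_2^\top AY_3\big).
\]
By \eqref{eq:polar}, its four real coordinates satisfy the hypothesis of Lemma \ref{lem:uniform} with $R=R_n\le7R_N$. We apply that lemma three times.
\begin{enumerate}
\item[(a)] Use single observations, the functions $f_A$, and $\phi=\clip$. For every $A$, the empirical measure of $x_A$ is $(L,\xi)$-close to $f_A(Y_1)$.
\item[(b)] Use blocks and $\phi(M,\alpha,\beta)=\int_0^1\clip(q_p(M);\alpha,\beta)\,dp$. By Lemma \ref{lem:reflect}, for every $A$, the measure $\nu_A$ is $(L,\xi)$-close to a centered log-concave variable.
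\item[(c)] Use blocks and $\phi=h$ on $\mathcal P=\{(t,s):0<s\le L,\ |t|\le\min\{2s,L\}\}$, as Lemma \ref{lem:influence} allows. For a centered clean block, Lemma \ref{lem:reflect} gives
\[
\E h(M,t,s)=\E q_{1-p}(M)\cdot\E F\big((q_p(M)-t)/s\big)=0
\]
for each fixed $(t,s)$. Hence $|\frac1n\sum_jh(M_j,t,s)|\le\xi$ for all $A$ and all $(t,s)\in\mathcal P$.
\end{enumerate}
Work on the intersection of these events. Fix $A$, and let $a,b,t,s$ be the data-dependent quantities that define $\Refl_A$. By (b) and Lemma \ref{lem:onedim}(i) and (iv), we have $[a,b]\subseteq[-L/2,L/2]$ and $\operatorname{dist}(0,[a,b])\le9\xi$.

If $s\le9\xi$, every point of $[a,b]$ has absolute value at most $27\xi$. If $s>9\xi$, then $|t|\le s+9\xi\le2s$, so $(t,s)\in\mathcal P$. By (c), the numerator in $\Refl_A$ is then at most $n\xi$ in absolute value. The denominator is at least $9n/32$, because $F\ge9/16$ on $[-1,1]$ and $\nu_A[a,b]\ge1/2$. So the ratio is at most $4\xi$ in absolute value, and \eqref{eq:clip} gives $|\Refl_A|\le9\xi$. In both cases $|\Refl_A|\le27\xi$.

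By (a) and Lemmas \ref{lem:smallball} and \ref{lem:onedim}(iii), $|T_A|\le8000\xi$ for all $A$. Therefore $\|\widehat\Sigma-\Sigma\|\le C(R_N+\sigma_*\gamma)$. This implies \eqref{eq:covfull}, since $R_N\le R_m$ and $\eps\le\Lambda$.

\emph{Case $\gamma>c_0$.} Now $\Lambda\ge c_0^2/4$. Apply Lemma \ref{lem:few} with $j=\lceil m/4\rceil$, for which $R_j\le4R_m$ and $\ell\le C(1+\Lambda)\le C\Lambda$. Lemma \ref{lem:majority} gives $|T_A|\le C(\sqrt{1+\Lambda}\,R_m+\Lambda\sigma_*)$ for all $A$, and \eqref{eq:reduce} finishes the proof.
\end{proof}

\section{Statistical optimality}\label{sec:lower}

In this section the estimator may depend on $\Sigma$, $k$ and $\delta$, and the adversary may be randomized. We use three standard facts.

First, let $G$ be a centered Gaussian vector with weak variance $\sigma^2$. Then $\E\|G\|$ is monotone in the covariance of $G$, and $\operatorname{Var}\|G\|\le\sigma^2\le\frac\pi2(\E\|G\|)^2$. The Paley--Zygmund inequality therefore gives
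\begin{equation}\label{eq:pz}
\Pr\big(\|G\|\ge\tfrac12\E\|G\|\big)\ge1/11 .
\end{equation}

Second, an $n_1\times n_2$ standard Gaussian matrix has expected operator norm at most $\sqrt{n_1}+\sqrt{n_2}$. Its norm exceeds this value by $x$ with probability at most $e^{-x^2/2}$ \cite[Theorem II.13]{DS01}.

Third, we use the following two-point bound; compare \cite{CGR18} and \cite[Theorem 5.1]{Ham26}. \emph{If two laws with parameters $\theta_0,\theta_1$ are within total variation distance $2\eps$, then under one of them, and a suitable adversary, the error is at least $\|\theta_0-\theta_1\|/2$ with probability at least $1/4$.} Indeed, couple the two clean samples optimally, observation by observation. The median of $\operatorname{Bin}(N,2k/N)$ is $2k$ \cite{KB80}, so with probability at least $1/2$ the samples differ in at most $2k$ places. On that event both adversaries can produce the same data.

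\begin{proposition}\label{prop:lowmean}
Fix a seminorm, $\Sigma$, $N$, $k<N/2$ and $\delta\le1/50$. For every estimator there are a mean $\mu$ and an adversary such that, with probability greater than $\delta$, the error is at least $c$ times the expression in parentheses in \eqref{eq:meanrate}.
\end{proposition}

\begin{proof}
It suffices to treat the three terms separately. Choose a Euclidean unit vector $x$ with $\|\Sigma^{1/2}x\|=\sigma$, and let $r=\Phi^{-1}(1/2+\eps)$. The laws $\mathcal N(\pm r\Sigma^{1/2}x,\Sigma)$ are within total variation distance $2\Phi(r)-1=2\eps$. So the two-point bound gives the error $\sigma r\ge c\sigma\eps\sqrt{\log(e/(1-2\eps))}$.

For the other terms we use the posterior symmetrization of Peng and Neykov \cite{PN26}, with a Gaussian prior. Draw $\mu\sim\mathcal N(0,\Sigma)$ and then $m$ observations from $\mathcal N(\mu,\Sigma)$. Draw $\mu'$ independently from the posterior given these observations. Append $k$ observations from $\mathcal N(\mu,\Sigma)$ and $k$ from $\mathcal N(\mu',\Sigma)$. Given $\mu$, the result is a contaminated sample with mean $\mu$. Given $\mu'$, it is a contaminated sample with mean $\mu'$.

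The difference $\mu-\mu'$ is centered Gaussian with covariance $2\Sigma/(m+1)\succeq\Sigma/m$. By the triangle inequality, for every $y>0$, the worst-case probability of an error at least $y/(2\sqrt m)$ is at least $\frac12\Pr(\|G\|\ge y)$. For $y=w/2$ this is at least $1/22>\delta$ by \eqref{eq:pz}. For $y=\sigma\Phi^{-1}(1-2\delta)\ge c\sigma\sqrt u$ it is at least $2\delta$, as one sees from a marginal of $G$ with variance $\sigma^2$.
\end{proof}

For the covariance we work on the neighborhood $\mathcal U=\{\Gamma:\frac12\Sigma\preceq\Gamma\preceq2\Sigma\}$. Replacing $\Sigma$ by $\Gamma\in\mathcal U$ increases $R_N$ and $\sigma_*$ by a factor of at most $2$. To see this, write an $\mathcal N(0,2\Sigma)$ vector as an $\mathcal N(0,\Gamma)$ vector plus independent Gaussian noise, and apply Jensen's inequality conditionally. So \eqref{eq:covrate} holds uniformly on $\mathcal U$, and the next result matches it. For clean data and unitarily invariant norms, related lower bounds appear in \cite{MW15}.

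\begin{proposition}\label{prop:lowcov}
Fix a seminorm, $\Sigma$, $k<N/2$, and $\delta\le1/50$ with $u\le N$. For every estimator there are $\Gamma\in\mathcal U$ and an adversary such that, for clean law $\mathcal N(0,\Gamma)$, the error is at least $c\sigma_*\gamma$ with probability greater than $\delta$. If $N\ge C\operatorname{rank}(\Sigma)$, the same holds with $c(R_N+\sigma_*\gamma)$.
\end{proposition}

\begin{proof}
The argument uses only distances between elements of $\mathcal U$. We may therefore restrict to the range of $\Sigma$, pass to the seminorm $\|\Sigma^{1/2}\cdot\Sigma^{1/2}\|$, and assume $\Sigma=I_d$ and $\sigma_*>0$.

\emph{The term $\sigma_*\gamma$.} Choose $\Delta$ with $\|\Delta\|_F=1$ and $\|\Delta\|=\sigma_*$. For $0\le r\le1/2$, the matrix $I_d+r\Delta$ lies in $\mathcal U$. The Kullback--Leibler divergence of $\mathcal N(0,I_d+r\Delta)$ from $\mathcal N(0,I_d)$ is at most $r^2/2$, since $x-\log(1+x)\le x^2$ for $|x|\le1/2$. For $r=\eps$, Pinsker's inequality and the two-point bound give the error $\sigma_*\eps/2$. For $r=\frac12\sqrt{u/N}$, the clean samples have divergence $\mathrm{KL}\le u/8$. Any test between them has an error probability of at least $\frac14e^{-\mathrm{KL}}>\delta$ \cite[Theorem 2.2]{Tsy09}. This gives the error $\frac14\sigma_*\sqrt{u/N}$.

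\emph{Reduction of $R_N$ to a Gaussian matrix.} Let $Q$ be a $d\times d$ standard Gaussian matrix, $H=Q+Q^\top$ and $\omega=\E\|H\|$. Symmetrization and \eqref{eq:polar} give $R_N\le\E\|\frac1N\sum_i(Y_iY_i'^\top+Y_i'Y_i^\top)\|$. Given the $Y_i$, the matrix $\frac1N\sum_iY_iY_i'^\top$ is distributed as $N^{-1/2}S^{1/2}Q$, where $S=\frac1N\sum_iY_iY_i^\top$. By monotonicity in the covariance, for $N\ge d$,
\[
R_N\le\E\|S\|_\op^{1/2}\cdot\omega/\sqrt N\le2\omega/\sqrt N .
\]
If $\omega\le4\sigma_*$, then $R_N\le8\sigma_*\gamma$ and we are done. So assume $\omega>4\sigma_*$, which forces $d\ge2$.

Let $d_1=\lfloor d/2\rfloor$ and $d_2=d-d_1$. For an orthogonal projection $P$ of rank $d_1$, put $\Pi_PH=PH(I_d-P)+(I_d-P)HP$. The average of $\Pi_P$ over a uniformly random $P$ is self-adjoint, annihilates $I_d$, and commutes with orthogonal conjugation. Traceless symmetric matrices form an irreducible representation, so the average acts on them as a scalar. Comparing traces, this scalar is $2d_1d_2/((d+2)(d-1))\ge2/5$. Also $\|I_d\|\,\E|\tr H|/d\le2\sigma_*$. By Jensen's inequality, some $P$ satisfies
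\[
\E\|\Pi_PH\|\ge\tfrac25(\omega-2\sigma_*)\ge\omega/5 .
\]

\emph{A regression submodel.} Use coordinates adapted to this $P$. For a $d_2\times d_1$ matrix $\Theta$, let
\[
\Gamma_\Theta=\begin{pmatrix}I_{d_1}&\Theta^\top\\ \Theta&I_{d_2}+\Theta\Theta^\top\end{pmatrix},\qquad O(\Theta)=\begin{pmatrix}0&\Theta^\top\\ \Theta&0\end{pmatrix}.
\]
Under $\mathcal N(0,\Gamma_\Theta)$, the first block of an observation is standard Gaussian. The second block is $\Theta$ times the first plus independent standard Gaussian noise. Give $\Theta$ independent $\mathcal N(0,1/N)$ entries, draw a clean sample, and let $\Theta'$ be an independent draw from the posterior.

Condition on the first blocks, and let $S_1$ be their sample covariance. The pair $(\Theta,\Theta')$ is then centered Gaussian and exchangeable, so $D=\Theta-\Theta'$ and $\bar\Theta=(\Theta+\Theta')/2$ are independent. The rows of $D$ are independent with covariance $\frac2N(I_{d_1}+S_1)^{-1}$, which is twice the posterior covariance. Moreover,
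\[
\Gamma_\Theta-\Gamma_{\Theta'}=O(D)+\begin{pmatrix}0&0\\0&D\bar\Theta^\top+\bar\Theta D^\top\end{pmatrix}.
\]
Since $\bar\Theta$ is symmetrically distributed, $\|\Gamma_\Theta-\Gamma_{\Theta'}\|\ge\|O(D)\|$ with probability at least $1/2$ given $D$.

If $\|S_1\|_\op\le3$, the covariance of $D$ dominates $\frac1{2N}$ times the identity. The off-diagonal block of $\Pi_PH$ has independent entries of variance $2$, so conditionally $\E\|O(D)\|\ge\omega/(10\sqrt N)$. By \eqref{eq:pz}, the triangle inequality and the exchangeability of $\Theta,\Theta'$ given the sample, every estimator satisfies
\[
\Pr\Big(\|\widehat\Sigma-\Gamma_\Theta\|\ge\frac{\omega}{40\sqrt N}\Big)\ge\frac1{44}\Pr(\|S_1\|_\op\le3).
\]
For $N\ge Cd$, each of the events $\|S_1\|_\op>3$ and $\|\Theta\|_\op>1/4$ has probability at most $10^{-3}$. When $\|\Theta\|_\op\le1/4$, the eigenvalues of $\Gamma_\Theta$ lie in $[9/16,25/16]$, so $\Gamma_\Theta\in\mathcal U$. Hence, for some $\Gamma\in\mathcal U$, the error is at least $R_N/80$ with probability at least $0.999/44-0.001>1/50$.
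\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:mean} and Proposition \ref{prop:lowmean} determine the minimax error for the unconstrained Gaussian mean up to an absolute constant, and show that adaptation to $\Sigma$, $\eps$ and $\delta$ is free. For the covariance, our bounds match when $\eps$ is bounded away from $1/2$, $u\le N$ and $N\ge C\operatorname{rank}(\Sigma)$. We do not claim that \eqref{eq:covfull} is sharp as $\eps\uparrow1/2$. Some condition on $N$ is needed for $R_N$ to be a lower bound: in the operator norm, the zero matrix beats the sample covariance when $N$ is much smaller than $\mathbf r(\Sigma)$.

When $V$ or $\mathcal A$ is finite, the minimizations in \eqref{eq:muhat} and \eqref{eq:sigmahat} are linear programs. This covers the maximum norm on vectors, the entrywise maximum norm on matrices, and any single functional such as the trace. We make no computational claim for other norms. In the Euclidean norm, the statistical query lower bound of \cite{DKS17} suggests that an error linear in $\eps$ cannot be reached in polynomial time.

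Finally, Theorem \ref{thm:sym} needs only symmetry, whereas Lemma \ref{lem:reflect} relies on the invariance of a Gaussian sample under rotations that mix observations. We do not know whether \eqref{eq:covrate} has an analog for general elliptical distributions.

\end{document}
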